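\documentclass[11pt,oneside,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\title{Stability conditions and spherical objects on local del Pezzo threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\D}{\mathcal D}
\newcommand{\OO}{\mathcal O}
\newcommand{\B}{\mathcal B}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cP}{\mathcal P}
\newcommand{\m}{\mathfrak m}
\newcommand{\PP}{\mathbb P}
\newcommand{\C}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\ext}{\operatorname{ext}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Pic}{\operatorname{Pic}}
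\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\Geo}{\operatorname{Geo}}
\newcommand{\sh}{\operatorname{sh}}

\begin{document}

\begin{abstract}
Let $Z$ be a del Pezzo surface with very ample anticanonical bundle, and let $\D$ be the derived category of coherent sheaves on the total space of $\omega_Z$ supported on the zero section. For $Z=\PP^1\times\PP^1$ we prove that the whole space of stability conditions on $\D$ is connected, we classify the spherical objects, and we find generators for the group of autoequivalences. For the other surfaces we deduce the first and third statements from a conjecture of Bridgeland, applied to one K3 surface.
\end{abstract}

\maketitle

\section{Introduction}

Let $Z$ be a complex del Pezzo surface with $K_Z^2\geq 3$. Let $\pi\colon X\to Z$ be the total space of its canonical bundle, with zero section $\iota\colon Z\to X$, and let $\D\subset D^b(X)$ consist of the objects supported on $Z$. Bridgeland \cite{B1} used helices to construct t-structures on $\D$ when $Z=\PP^2$, and named $\PP^1\times\PP^1$ as a more difficult case. The construction was extended to del Pezzo surfaces in \cite{BS}. This paper asks whether $\D$ has stability conditions, spherical objects or symmetries which cannot be reached from these t-structures.

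Earlier work describes the part which can be reached. Bridgeland \cite{B2} and Bayer and Macr\`i \cite{BM} described one component of $\Stab(\D)$ for $Z=\PP^2$, together with the autoequivalences preserving it. Parts of the corresponding component for other surfaces are studied in \cite{HH,Xi}. The helices themselves, and the associated non-commutative resolutions, are known to be related by mutations \cite{Bo,NV}. These results do not exclude further components. Connectedness is known for some local categories supported on curves \cite{HW,IUU}, but it fails for some compact Calabi--Yau threefolds \cite{No}.

\subsection{}
Write $\Phi_S$ for the twist functor of a spherical object $S$. Let $G\subset\Aut\D$ be the group generated by $\Phi_{\OO_Z}$, the shift, and tensor products with line bundles pulled back from $Z$.

\begin{thm}\label{one}
Let $Z=\PP^1\times\PP^1$. Then the following hold.
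\begin{itemize}
\item[(a)] The space $\Stab(\D)$ is connected.
\item[(b)] For every $\C$-linear exact autoequivalence $\Psi$ of $\D$ there is a $\gamma\in G$ such that $\gamma\Psi$ permutes the skyscraper sheaves.
\item[(c)] Every spherical object of $\D$ lies in the $G$-orbit of $\OO_Z$.
\end{itemize}
\end{thm}

In particular, every finite length heart in $\D$ is joined to those of \cite{BS} by a path of stability conditions. The proof also applies to $\PP^2$.

\subsection{}
Most of the argument works in general. Let $Y\to Z$ be the K3 double cover branched over a very general curve in $|-2K_Z|$, and let $\Sigma$ be the component of $\Stab(Y)$ constructed in \cite{B3}.

\begin{thm}\label{two}
Let $Z$ be any del Pezzo surface with $K_Z^2\geq 3$. If every autoequivalence of $D^b(Y)$ preserves $\Sigma$, then statements (a) and (b) hold for $Z$.
\end{thm}

The hypothesis is part of \cite[Conjecture 1.2]{B3}. It was proved in Picard rank one in \cite{BB}. A proposed general proof is mentioned in \cite{Ou}, but I know of no written account, so Theorem \ref{two} is conditional. In Section 6 we prove what is needed for $\PP^1\times\PP^1$. That argument does not cover surfaces containing a $(-1)$-curve. We prove nothing about degrees one and two, or about the homotopy type of $\Stab(\D)$.

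The proof has three parts. In Section 3 we show that autoequivalences permute the components of $\Stab(\D)$ transitively, by recovering a crepant resolution from an arbitrary stability condition. The strategy is that of \cite{BKR,To}, and Ouchi \cite{Ou} uses a similar one for K3 surfaces. In Sections 4 and 5 we transfer spherical objects and autoequivalences from $X$ to $Y$, and lift the resulting relations back. In Section 6 we minimize the mass of an object of $D^b(Y)$. The idea of studying mass on a metric completion of the stability space appears in the work of Fan, Lee and Li \cite{FLL} on contractibility. We use a lower bound for its slope rather than convexity.

\section{Preliminaries: Masses, flops and helices}

Put $R=\bigoplus_k H^0(Z,\omega_Z^{-k})$, with irrelevant ideal $\m$. This ring is generated by $R_1$, and $X\to W=\operatorname{Spec}R$ is a crepant resolution. The grading coming from the scaling action of $\C^*$ will be called \emph{weight}. Elements of $\m$ act nilpotently on each $E\in\D$, and hence by zero if $\End(E)=\C$. We write $K=K_Z$, and $p\in K(\D)$ for the class of a point.

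Stability conditions are assumed to have the support property, and central charges are denoted $\cZ$. Thus only finitely many classes of semistable objects have $|\cZ|$ below a given bound. If $E$ has Harder--Narasimhan factors $A_i$ of phases $\phi_i$, put
\[m_t(E)=\sum |\cZ(A_i)|e^{t\phi_i},\qquad m=m_0.\]
Each $m_t$ is subadditive in triangles \cite[Proposition 3.3]{Ik}.

\subsection{Geometric stability conditions}
Given a set $M=\{C_i\}$ of disjoint $(-1)$-curves in $Z$, let $X_M\to W$ be the projective crepant resolution obtained by flopping them. Its exceptional locus consists of the blown-down surface $Z_M$ and the flopped curves. If $P$ is pulled back from $Z_M$, then the strict transform of $\pi^*(P+\sum a_iC_i)$ restricts to $P$ on $Z_M$, and has degree $a_i$ on the $i$th flopped curve.

Consider stability conditions on complexes supported on the exceptional locus. Let $\Geo(X_M)$ be the open set where all skyscraper sheaves are stable of the same phase. We normalize so that this phase is $1$ and $\cZ(p)=-1$, and write $\cZ=\alpha+i\theta$. Let $r$ denote multiplicity along $Z_M$.

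\begin{prop}\label{geo}
The set $\Geo(X_M)$ is connected. At each of its points $\theta$ is positive on curves, and the stable objects of class $\pm p$ are the shifts of skyscraper sheaves. If it is non-empty, then for any normalized $\cZ$ with $\theta$ positive on curves, it contains a point with central charge $\cZ+sr$ for $s\gg0$.
\end{prop}

\begin{proof}
We follow the argument for surfaces \cite[Lemma 10.1]{B3}. By Serre duality a stable object $E$ of phase in $(0,1)$ has $\Hom^j(E,\OO_x)=0$ unless $0\leq j\leq2$. Being torsion, it has cohomology only in degrees $-1$ and $0$, and $H^{-1}(E)$ is pure of dimension two. Likewise a stable object of phase $1$ is a skyscraper sheaf or the shift of a pure two-dimensional sheaf. So $\theta$ is positive on curves, and the heart is the tilt of the category of sheaves at slope $\theta/r=0$. In particular $\cZ$ determines the stability condition.

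Fix a Euclidean norm on the real Grothendieck group modulo $p$. Let $\mathcal C$ be the set of normalized $\cZ$, with $\theta$ positive on curves, for which there are $a,\epsilon>0$ such that
\[Q(v)=a\theta(v)^2+r(v)\alpha(v)-\epsilon\|v\|^2\]
is non-negative on slope semistable torsion-free sheaves on $Z_M$ and on sheaves of dimension at most one. The last condition holds for large $a$, since the cone of curves is finitely generated. The set $\mathcal C$ is open, and $a,\epsilon$ can be chosen locally constant. For semistable sheaves, the Bogomolov inequality and the Hodge index theorem give, locally uniformly in $\cZ$,
\begin{equation}\label{bog}
r\alpha\geq\epsilon_0\|v\|^2-C(\theta^2+r^2).
\end{equation}
Adding $sr$ for $s\geq0$ therefore preserves $\mathcal C$, and moves any line segment into it. So $\mathcal C$ is connected.

Suppose $\cZ$ comes from $\Geo(X_M)$. By openness so does $\cZ-(\eta+i\mu)r$, for some $\eta>0$ and all $|\mu|\leq\eta$. Hence $\alpha\geq\eta r$ on semistable sheaves with $|\theta|\leq\eta r$. Together with \eqref{bog} this gives $\cZ\in\mathcal C$.

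Suppose also that $\cZ$ is rational. The form $Q$ is negative definite on $\ker(\cZ+sr)$ for all $s\geq0$. An object of the heart which is stable for all $s\gg0$ is killed by $\m$. It is a sheaf of dimension at most one, or a slope semistable sheaf $F$ on $Z_M$, or an extension of a finite length sheaf by such an $F[1]$. In each case $Q\geq0$. Induction on $\theta$, as in \cite[Theorem 3.5]{BMS}, now gives $Q\geq 0$ on all semistable objects.

By \cite[Appendix A]{BMS} the stability condition therefore deforms over a neighbourhood of locally uniform size. Skyscraper sheaves remain stable there because $Q(p)=0$. Thus the normalized part of $\Geo(X_M)$ is identified with an open and closed subset of $\mathcal C$.
\end{proof}

\subsection{Hearts from helices}
On $\PP^1\times\PP^1$ take the collection $(\OO,\OO(1,0),\OO(0,1),\OO(1,1))$. If $Z$ is presented as a blow-up of $\PP^2$, with exceptional curves $e_1,\dots,e_k$, put $I=\{1,\dots,\min(k,3)\}$ and take
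\[\Big(\OO,\ \OO(e_j)_{j\notin I},\ \OO(h-e_i)_{i\in I},\ \OO(h),\ \OO\big(2h-\textstyle\sum_{I}e_i\big)\Big).\]
These are full strong exceptional collections $(L_a)$; compare \cite{HP}. For $j\geq1$ the divisor $L_b-L_a-jK$ either has positive degree on a smooth anticanonical curve, or is a $(-2)$-class and has no cohomology there. By induction on $j$ it has no higher cohomology on $Z$.

So $T=\bigoplus\pi^*L_a$ is a tilting bundle, and $\Lambda=\End(T)$ is a graded algebra which is Cohen--Macaulay over $R$. As in \cite{B1,BS}, the nilpotent $\Lambda$-modules form a finite length heart $\B\subset\D$. It defines a connected region $U(\B)\subset\Stab(\D)$.

The module $\OO_x$ is one-dimensional at each vertex. Choose pairs $(a,b)$ which connect all the vertices, such that $L_b-L_a$ has a section not vanishing at $x$. For $c_{ab}>0$ the function
\begin{equation}\label{lambda}
\lambda=\sum c_{ab}(\dim_a-\dim_b)
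\end{equation}
is positive on proper non-zero submodules of $\OO_x$. Hence $\OO_x$ is stable for $\cZ=\lambda+i\dim$. On curves, $\lambda$ is given by the divisor $\sum c_{ab}(L_b-L_a)$.

The pairs with $L_b-L_a$ base point free already connect all the vertices. So every $U(\B)$ meets $\Geo(X)$, and all these sets lie in one component $\Stab^\dagger(\D)$. The object $\OO_Z$ is simple in $\B$. Its twist functor takes one of the two tilts of $\B$ at $\OO_Z$ to the other, and the regions of both tilts adjoin $U(\B)$ \cite[Section 7]{BSm}. Thus $G$ preserves $\Stab^\dagger(\D)$.

\section{Moduli of points and components of $\Stab(\D)$}

\subsection{Openness and semistable reduction}
Fix any $\sigma\in\Stab(\D)$. We do not know in advance that its semistable objects form bounded families, so we prove the two facts we need directly. Compare \cite{AP,La}.

\begin{lemma}\label{open}
Let $V$ be a variety, and $\cP$ a perfect complex on $V\times X$ supported on $V\times Z$, whose fibres have non-zero class. The set of $v\in V$ for which $\cP_v$ is semistable of phase $\phi$ is open.
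\end{lemma}

\begin{proof}
Call such points good. It is enough to derive a contradiction when $V$ is irreducible, contains a good point $v_0$, and has a dense set of bad points. Resolving, compactifying and extending $\cP$, we can assume that $V$ is smooth and projective of dimension $k\geq1$.

The function $\mu=\frac12(e^{-\phi}m_1+e^{\phi}m_{-1})$ is subadditive, and takes finitely many values below any bound. On the fibres of $\cP$ it equals $\mu_0=|\cZ(\cP_v)|$ at good points, and is at least $\mu_0+c$ at bad points, for some $c>0$.

Suppose that $f\colon V\to\PP^k$ is finite of degree $n$, and has a fibre consisting of good points. Let $F\colon D^b(\PP^k)\to\D$ be the functor with kernel $f_*\cP$. Let $\Gamma\subset\PP^k$ be a subscheme of length $N=\binom{j+k}{k}$ lying on no hypersurface of degree $j$. The sheaves $I_\Gamma(j-i)$ for $0\leq i\leq k$ have cohomology of total dimension $O(j^{k-1})$. By Beilinson's resolution $I_\Gamma(j)$ is built from $O(j^{k-1})$ copies of finitely many fixed objects. Hence
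\[\mu(F(\OO_\Gamma))=\mu(F(\OO(j)))+O(j^{k-1}),\]
uniformly in $\Gamma$.

If $\Gamma$ is the fat point under the good fibre, the left side is $Nn\mu_0$. By density we can instead take $N$ distinct images of bad points, outside the branch locus. Then the left side is at least $N(n\mu_0+c)$. For large $j$ this is a contradiction.

It remains to find $f$. If $k=1$, take a function whose only pole is $v_0$. If $k>1$, take a general projection. The preimage of a general line through $f(v_0)$ is a smooth connected curve, which has only finitely many bad points by the case $k=1$.
\end{proof}

Put $O=\C[[\tau]]$. Take an $O$-point of $X$ with closed point in $Z$ and generic point $y\notin Z$. A \emph{model} is a complex $L$ of $\Lambda\otimes O$-modules, perfect over $O$, with generic fibre $\OO_y$ and special fibre $L_0\in\D$. By semicontinuity there are non-zero maps in both directions between the special fibres of any two models.

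\begin{lemma}\label{langton}
Some model has semistable special fibre. In particular $\cZ(p)\neq0$.
\end{lemma}

\begin{proof}
Choose $L$ to minimize first $m(L_0)$, then the top phase $\phi^+(L_0)$, and then the mass of the top factor $A$. This is possible because the values are discrete, and $\phi^+$ is bounded below by the preceding remark.

Let $B$ be the cone of $A\to L_0$, and let $L'$ be the fibre of $L\to B$. There is a triangle $B\to L'_0\to A$. By minimality $L'_0$ has the same mass and top phase as $L_0$. Its top factor embeds in $A$, and hence equals $A$. So $L'_0=A\oplus B$, and $L'$ is again minimal.

Repeating gives a tower of models whose transition maps on special fibres are the projections to $A$. The homotopy limit $\tilde A$ is derived $\tau$-complete with special fibre $A$, so it is perfect over $O$. Let $A'\to\OO_y\to B'$ be the generic fibre of the triangle on $\tilde A\to L$. By semicontinuity
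\[\Hom^{<0}(A',A')=0=\Hom^{\leq0}(A',B').\]
Away from $y$ we have $A'=B'[-1]$, so both objects vanish there. Also $A'\neq0$, since $A$ has non-zero class. Hence $A'=F[j]$ for a non-zero finite length sheaf $F$ at $y$.

The second vanishing now gives $H^i(B')=0$ for $i\leq -j$. So $F=H^{-j}(\OO_y)$ and $B'=0$. Thus $\tilde A$ is the required model.
\end{proof}

\subsection{Recovering a resolution}
Call $\sigma$ \emph{generic} if $\cZ$ is rational and no semistable object has central charge in $(0,1)\cdot\cZ(p)$. Since $p$ is primitive, generic stability conditions are dense.

\begin{thm}\label{bkr}
If $\sigma$ is generic, then $\sigma\in\Psi(\Geo(X_M))$ for some $M$ and some $\C^*$-equivariant Fourier--Mukai equivalence $\Psi\colon D^b(X_M)\to D^b(X)$ fixing the skyscraper sheaves of $X\setminus Z$.
\end{thm}

\begin{proof}
Let $\mathfrak M$ be the algebraic space of simple, compactly supported complexes on $X$ with no negative self-extensions \cite{In,Li}. It is a countable union of open subspaces of finite type. The closure of $X\setminus Z$ in $\mathfrak M$ maps to $W$, by the action of $R$. It carries a universal family $\cP$, normalized by trivializing $\det R\Gamma$, because $\chi(\OO_X,p)=1$.

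Remove the points over the vertex which are not $\sigma$-stable. By Lemma \ref{open} we obtain an open subspace $X'$, on whose central fibre the phase is locally constant. An arc in $W$ with generic point in $X\setminus Z$ lifts to $X'$ by Lemma \ref{langton}. The lift is unique, since stable objects with non-zero maps in both directions are isomorphic. So $X'$ is separated.

\emph{Step 1: $X'$ is smooth and crepant.} We use the local argument of \cite[Section 6]{BKR}. The complex on $X'\times X'$ with fibres $\RHom(\cP_y,\cP_{y'})$ is supported on $X'\times_WX'$, which has codimension at least two. Near the diagonal, but off it, stability and Serre duality confine its fibres to degrees $1$ and $2$. So it vanishes there by \cite[Corollary 5.2]{BKR}.

Near $y$, its restriction to $\{y\}\times X'$ has length three and is supported at $y$. The top cohomology is $\OO_y$, because the Kodaira--Spencer map is injective. By \cite[Corollary 5.3]{BKR} the space $X'$ is smooth at $y$, and $\Ext^*(\cP_y,\cP_y)=\bigwedge^*T_yX'$.

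The trace of the triple product is then a nowhere vanishing $3$-form on $X'$. The units on $X\setminus Z$ are constant, so this form is a constant multiple of the volume form $\Omega$ of $X$.

\emph{Step 2: $X'$ is proper over $W$.} The closure of the graph of $X\dashrightarrow X'$ surjects onto $Z$. Since $\C$ is uncountable, the valuation defined by $Z$ has a centre on $X'$.

On either space, a divisorial valuation along which $\Omega$ has order zero is centred on a divisor. One along which $\Omega$ has order one comes from blowing up a curve. So the largest common open set $U$ of $X$ and $X'$ meets every divisor, and the curves of $X'\setminus U$ inject into the finite set of curves of $X\setminus U$.

Suppose $X'\setminus U$ had an isolated point. The graph has no divisor over that point, so $X'\dashrightarrow X$ is a morphism there. It preserves $\Omega$, and so is an open immersion there, a contradiction. Separated irreducible curves are quasi-compact. Hence $X'$ is of finite type, and is proper by the lifting of arcs. Its central fibre is connected, so we can normalize all the phases to be $1$.

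\emph{Step 3: $X'=X_M$.} Write $\theta=\chi(\xi,-)$ with $\xi\in K(X)_\Q$. Let $\omega$ be the determinant of the rank zero class $\RHom_X(\xi,\cP)$ on $X'$. Let $C$ be the normalization of a compact curve in $X'$. Let $F\neq0$ be the pushforward to $X$ of $\cP|_C$, twisted by a line bundle on $C$.

If $A$ is stable of phase at least $1$, the complex $\RHom_X(A,\cP|_C)$ lies in degrees $\geq1$. So $\Hom(A,F)=0$. If $A$ is stable of phase at most $0$, the complex lies in degrees $\leq2$ and its $H^2$ is torsion. So $\Hom(F,A)=\Hom^3(A,F)^*=0$. Thus $F$ has phases in $(0,1)$, and $\omega\cdot C=\theta(F)>0$.

By the negativity lemma, the strict transform of $\omega$ on $X$ is pseudo-effective on $Z$. Let $M$ be the support of the negative part of its Zariski decomposition. The strict transform on $X_M$ is nef, and hence semiample by the base point free theorem. By the negativity lemma again, it agrees with $\omega$ on a common resolution. So $\omega$ is semiample, and therefore ample. We obtain a crepant morphism $X_M\to X'$, which must be an isomorphism.

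Distinct fibres of $\cP$ are now orthogonal by the argument of Step 1, so $\cP$ defines an equivalence as in \cite{BKR}. Finally, the set of elements of $\C^*$ mapping $X'$ into itself is open, by properness, and closed under multiplication. It is therefore all of $\C^*$, and the normalized family is equivariant.
\end{proof}

Call an autoequivalence of $D^b(X)$ \emph{graded} if it is a $\C^*$-equivariant Fourier--Mukai functor fixing the skyscraper sheaves of $X\setminus Z$.

\begin{cor}\label{trans}
Every component of $\Stab(\D)$ is the image of $\Stab^\dagger(\D)$ under a graded autoequivalence.
\end{cor}

\begin{proof}
By Proposition \ref{geo}, it is enough to show that every $M$ arises in Theorem \ref{bkr} from a point of $\Stab^\dagger(\D)$. This is clear if $M$ is empty. Otherwise present $Z$ as a blow-up so that $M$ lies in $\{e_1,\dots,e_k\}$ or in $\{h-e_1-e_2,e_3,\dots,e_k\}$. Each curve in $M$ is then of the form $L_b-L_a$.

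In \eqref{lambda}, give these pairs a large coefficient $N$, and give the base point free pairs coefficient $1$. A general $\OO_x$ is stable, so $\cP$ agrees with the diagonal in codimension one. Hence $\omega$ is a positive multiple of the strict transform of $\pi^*(\omega_0+N\sum C_i)$, with $\omega_0$ ample. This class is ample on $X_M$. The same remains true after a small generic perturbation, so $X'=X_M$.
\end{proof}

\section{Spherical objects and the K3 double cover}

Fix a very general $g\in R_2$, and let $\rho\colon Y\to Z$ be the double cover $\eta^2=g$. It is a very general quadric section of the projective cone over $Z$. Hence $\Pic Y=\rho^*\Pic Z$ by the Noether--Lefschetz theorem of \cite{RS}, which applies because the canonical sheaf of the cone is $\OO(-2)$.

Write Mukai vectors as $(r,\ell,s)$ with $\ell\in\Pic Z$, so that the pairing is $2\ell\cdot\ell'-rs'-r's$. They form a lattice $N$. Objects pulled back from $Z$ span the sublattice
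\[N_0=\{(r,\ell,s):s\equiv r+\ell^2 \bmod 2\},\]
which does not contain the class $e=(0,0,1)$ of a point.

\subsection{Factorizations}
A \emph{factorization} is a $\C^*$-equivariant vector bundle $P=\bigoplus P^j$ on $X$, with an operator
\[\partial=d+th_1+t^2h_2+\cdots,\qquad \partial^2=tg,\]
such that the \emph{reduction} $(P,d)$ lies in $\D$. Here $\partial$ has degree $1$ and weight $0$, and the variable $t$ has degree $2$ and weight $-2$. Maps of all weights form complexes $\Hom(P,P')[t]$.

Call $P$ \emph{projective} if it is a sum of summands of $T$. By homological perturbation, a projective factorization with acyclic reduction is contractible.

A spherical object $S\in\D$ is an isolated point of $\mathfrak M$, so it is fixed by $\C^*$. Since central extensions of $\C^*$ by $\C^*$ split, $S$ can be made equivariant.

\begin{lemma}\label{lift}
The object $S$ is the reduction of a projective factorization $P$ with all $h_k\in\m\End(P)$. It maps to any other factorization with reduction $S$, by a closed map reducing to a quasi-isomorphism.
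\end{lemma}

\begin{proof}
Write $g=\sum f_af'_a$ with $f_a,f'_a\in R_1$, and take a projective resolution $(P,d)$ of $S$. Each $f_a$ is null-homotopic. As in \cite{Ei}, the homotopies extend to an operator over $\C[t_a]$ with square $\sum t_af_a$, since the obstructions lie in $\Hom^{<0}(S,S)=0$. Now put $t_a=tf'_a$. The obstructions to extending a quasi-isomorphism in powers of $t$ also lie in $\Hom^{<0}(S,S)$.
\end{proof}

Regard $\eta$ as a weight one section of the algebra $\rho^*\pi_*\OO_X$. Let $\varepsilon$ act on $P^j$ by $(-1)^j$, and define the \emph{shadow}
\[\sh(P)=\big(\rho^*\pi_*P,\ \partial|_{t=1}+i\varepsilon\eta\big),\]
graded by degree plus weight. The differential squares to $g-\eta^2=0$. This is a form of Kapranov's Koszul duality for quadrics \cite{Ka}.

The filtration by weight is finite in each degree. The first page of its spectral sequence is the pullback of the cohomology of $(\pi_*P,d)$. So $\sh(P)$ lies in $D^b(Y)$ and has class in $N_0$. By Lemma \ref{lift} we obtain an object $\sh(S)$ for each spherical $S$, well defined up to shift.

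Let $\varphi\colon P\to P'$ have weight $w$. Let $\sh(\varphi)$ be $\varphi$ followed by the sign $(-1)^{wk}$ on the $k$th term of $\sh(P')$. This respects composition and differentials, up to signs depending only on degrees and weights.

\begin{prop}\label{ff}
For projective factorizations, the map
\[\Hom(P,P')[t]\big|_{t=1}\longrightarrow\RHom_Y(\sh P,\sh P')\]
is a quasi-isomorphism. Moreover $\sh(\OO_Z)=\OO_Y$.
\end{prop}

\begin{proof}
Since $T$ is tilting, the first claim is local on $Z$. Work over an affine open set with fibre coordinate $y$, and write $g=by^2$ and $\eta=\eta_0y$. The Koszul resolution of $\OO_Z$ extends, globally, to a factorization $P_0$. At $t=1$ its operator is $y\Gamma$, where $\Gamma=\left(\begin{smallmatrix}0&1\\b&0\end{smallmatrix}\right)$.

The matrix $\Gamma+i\varepsilon\eta_0$ has equal kernel and image. So $\sh(P_0)$ is quasi-isomorphic to this kernel, which the first coordinate identifies with $\OO_Y$.

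Likewise the supercommutator with $\Gamma$ is exact on $2\times2$ matrices. So the cohomology of $\End(P_0)$ is free over $\OO_Z$ on $1$ and $\varepsilon\Gamma$. These act on the above kernel by $1$ and $-i\eta_0$. This proves the claim for $P=P'=P_0$.

It remains to see that $P_0$ generates locally. Let $w$ be the top weight occurring in the cohomology of $(P,d)$, and let $A$ be the weight $w$ part of $(P,d)$. The natural map of reductions $A\otimes P_0\to P$ extends in powers of $t$, because $(P,d)$ is acyclic in weights above $w$. The cohomology of its cone occupies a shorter interval of weights, and we conclude by induction.
\end{proof}

\subsection{Properties of the shadow}
A word $\gamma$ in the generators of $G$ also acts on $D^b(Y)$, with $\Phi_{\OO_Y}$ in place of $\Phi_{\OO_Z}$. Let $G_Y$ be the resulting group.

\begin{prop}\label{shadow}
Let $S\in\D$ be spherical. Then $\sh(S)$ is spherical, and $\sh(\gamma S)=\gamma\sh(S)$ up to shift. If $\sh(S)$ is a shift of a line bundle, then $S$ is a shift of $\iota_*L$ for a line bundle $L$.
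\end{prop}

\begin{proof}
Take $P$ as in Lemma \ref{lift}. Its endomorphism complex is homotopy equivalent to a free $\C[t]$-module on two generators, of degree and weight $(0,0)$ and $(3,-1)$. The differential vanishes by parity of weights. So $\sh(S)$ is spherical.

Compatibility with shifts and line bundles is clear. Let $P'$ be a projective lift of $\OO_Z$, and let $H$ be a finite free complex homotopy equivalent to $\Hom(P',P)[t]$. The cone of $H\otimes P'\to P$ has reduction $\Phi_{\OO_Z}(S)$. Its shadow is $\Phi_{\OO_Y}(\sh S)$ by Proposition \ref{ff}.

For the last statement, restrict $\sh(P)$ to a point of $Y$ over $z\in Z$. We get a free $\C[y]$-module with differential $\delta=d+yB$, where $yB$ raises weights. Some element of $R_1$ is non-zero at $z$, so $y$ kills the cohomology of $d$.

We claim that every $d$-cycle $c$ extends to a $\delta$-cycle by adding terms of higher weight. We have $\delta c=yc'$ with $\delta c'=0$. The lowest weight part $c'_0$ of $c'$ is a $d$-cycle, so $yc'_0=dc''$ for some $c''$. Then
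\[\delta(c-c'')=y(c'-c'_0-Bc'')\]
has the same form, and starts in higher weight. Weights are bounded in each degree, so the process stops.

The weight spectral sequence therefore degenerates on every fibre. If $\sh(S)$ is a shifted line bundle, then all derived fibres of $\pi_*S$ are one-dimensional. So $\pi_*S$ is a shifted line bundle, and the result follows because $\m$ kills $S$.
\end{proof}

\begin{prop}\label{auto}
Let $\Psi$ be a graded autoequivalence. There is an autoequivalence $\Psi'$ of $D^b(X)$ agreeing with $\Psi$ on the summands of $T$, and an autoequivalence $\Psi_Y$ of $D^b(Y)$, such that $\Psi_Y(\sh S)=\sh(\Psi'S)$ up to shift for all spherical $S$.
\end{prop}

\begin{proof}
Choose a graded Noether normalization $R'\subset R$ containing $g$. The algebra $\Lambda$ is free over $R'$. The isomorphism $\Lambda\cong\End(\Psi T)$ is graded, and is $R$-linear because $\Psi$ fixes the points of $X\setminus Z$.

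By \cite{Ri}, the tilting complex $\Psi T$ lifts to an invertible bounded complex $\Theta$ of graded $\Lambda^{\mathrm{op}}\otimes_{R'}\Lambda$-modules. We can take it, and its inverse, to be finitely generated and projective on each side. Put $\Psi'=-\otimes_\Lambda\Theta$.

Since $g\in R'$, this formula also defines a dg functor on projective factorizations. It is a quasi-equivalence, because tensoring with an acyclic complex of such bimodules gives contractible factorizations.

It therefore acts by a quasi-equivalence on the dg category formed by the complexes $\sh(P)$ and the maps $\sh(\varphi)$. This category contains the generator $\bigoplus\rho^*L_a$. By Proposition \ref{ff} its perfect derived category is $D^b(Y)$.
\end{proof}

\section{Autoequivalences of the double cover}

The group $\Aut(Y)$ normalizes $G_Y$. Put $G^+=G_Y\cdot\Aut(Y)$.

\subsection{Lattices}
A \emph{root} is a vector of square $-2$ in $N$, so that $rs=\ell^2+1$.

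\begin{lemma}\label{min}
For $\beta\in\Pic(Z)_\Q$ there is an $L\in\Pic Z$ with $|(\beta-L)^2|\leq\frac12$, unless $K^2\in\{3,4,5\}$ and $\beta\equiv K/2$ modulo $\Pic Z$. In that case, if $K^2\neq4$, one can achieve $\frac34$.
\end{lemma}

\begin{proof}
The case $Z=\PP^2$ is clear. Suppose $\beta\cdot f\notin\ZZ$ for some primitive isotropic $f$. Translate so that $0<|\beta\cdot f|\leq\frac12$. Adding $f$ changes $\beta^2$ by $2\beta\cdot f$, which gives the result.

Isotropic vectors span $\Pic(\PP^1\times\PP^1)$. On a blow-up, the vectors $h\pm e_i$ span the classes of even degree. So the only remaining cases are $\beta\equiv0$ and, on a blow-up, $\beta\equiv K/2$. In the latter use $K/2$ or $(h+\sum e_i)/2$, whose squares are $K^2/4$ and $K^2/4-2$.
\end{proof}

\begin{lemma}\label{orbits}
The group $G_Y$ acts transitively on the primitive isotropic vectors outside $N_0$, and on the roots in $N_0$.
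\end{lemma}

\begin{proof}
The twist $\Phi_{\OO_Y}$ sends $(r,\ell,s)$ to $(-s,\ell,-r)$. Apply Lemma \ref{min} to $\ell/r$. After tensoring we get $|s|<|r|$ for an isotropic vector with $r\neq0$, and for a root with $|r|\geq2$. The only exceptions are twists of $\pm(2,K,2)$ when $K^2=4$ or $3$. These lie on the wrong side of $N_0$.

A root of rank one is the class of a line bundle. A root of rank zero in $N_0$ has $s$ odd, so tensoring gives $s=1$, and twisting then gives rank $-1$.

An isotropic vector of rank zero outside $N_0$ is $(0,kf,s)$, with $f$ primitive isotropic and $s$ odd. Tensoring changes $s$ by any multiple of $2k$, and $\Phi_{\OO(f)}\Phi_{\OO}$ replaces $k$ by $k+s$. Euclid's algorithm leads to $\pm e$.
\end{proof}

\subsection{Crossing walls}
We recall some results of \cite[Sections 10--13]{B3}. Let $\mathbb D$ be the set of $z=B+i\omega\in\Pic(Z)_\C$ with $\omega$ in the positive cone, and put
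\[\cZ_z(r,\ell,s)=2z\cdot\ell-s-rz^2.\]
The \emph{hole} of a root is the locus where $\cZ_z$ vanishes on it. The quotient of $\Sigma$ by $\widetilde{GL}{}^+_2(\RR)$ is a Galois cover of the complement of the holes. Its deck transformations are autoequivalences acting trivially on $N$.

The \emph{slit} of a root of rank $r>0$ is the locus where $\cZ_z$ takes a value in $\RR_{\leq0}$ on it. Explicitly,
\[(B-\ell/r)\cdot\omega=0,\qquad \omega^2-(B-\ell/r)^2\leq 1/r^2 .\]
Holes and slits are locally finite. Let $U\subset\Sigma$ be the set where all skyscraper sheaves are stable of the same phase. Its quotient maps bijectively to the set of $z$ lying on no slit and with $\omega$ ample.

A general boundary point of $U$ is of one of two kinds. It may lie over the slit of a spherical bundle $A$. Then, for one choice of sign, all $\Phi_A^{\pm1}(\OO_y)$ are stable of the same phase, and the adjacent chamber is $\Phi_A^{\pm2}U$. Or it may lie over the wall of a $(-2)$-curve $C$, and then the adjacent chamber is $\Phi_{\OO_C(k)}^{\pm1}U$.

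In the first case $A$ lies in one half of the torsion pairs defining the nearby hearts, so it is slope semistable for $\omega$. It is slope stable, because $\omega$ is general and $\ell/r$ has denominator $r$.

\begin{prop}\label{group}
Every point of $\Sigma$ is taken into $\overline U$ by an element of $G^+$ fixing $\pm e$. Every autoequivalence preserving $\Sigma$ and $N_0$ lies in $G^+$.
\end{prop}

\begin{proof}
Call $\sigma$ \emph{good} if it satisfies the first statement. An autoequivalence which fixes $\pm e$ and takes a point of $U$ into $U$ permutes the skyscraper sheaves up to a shift, and so lies in $G^+$. Hence the second statement follows from the first and Lemma \ref{orbits}.

For the first, it is enough to show that all the functors attached to walls of $U$ lie in $G^+$. For curves this holds because $\OO_C=\Phi_{\OO(-C)}(\OO)$, and $\Phi_{\OO_C(k-1)}\Phi_{\OO_C(k)}$ is tensoring by $\OO(C)$ \cite[Lemma 4.15]{IU}. For bundles $A$ we use induction on the rank $r$, in the spirit of \cite{AB}. The case $r=1$ is clear.

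Let $r\geq2$, and let $\Omega\subset\mathbb D$ be the complement of the holes and of the slits of rank at least $r$. By induction, goodness is locally constant over $\Omega$. Put $v(A)=(r,\ell,s)$, and suppose first that Lemma \ref{min} gives an $L$ for which $\beta=\ell/r-L$ has $|\beta^2|\leq\frac12$.

\emph{Step 1.} The twist $\Phi_L$ acts on $\mathbb D$ by the involution $z-L\mapsto-(z-L)/(z-L)^2$. This divides $\omega^2$ by $|(z-L)^2|^2$. The set
\[\Omega_0=\{z:\omega^2>1/r^2,\ |(z-L)^2|<1\}\]
is connected, as one sees by shrinking $B-L$ to zero. Off the holes it lies in one component $\Omega_1$ of $\Omega\cap\Phi_L\Omega$. This component contains punctured neighbourhoods of the fixed points $L+i\omega$ with $\omega^2=1$. So it is $\Phi_L$-invariant.

We claim that, over $\Omega_1$, the point $\sigma$ is good if and only if $\Phi_L\sigma$ is. By symmetry and connectedness, it is enough to prove the forward implication over a general point of the slit of $L$. If $\gamma\sigma\in\overline U$, then $\gamma\sigma$ lies on the wall of a line bundle $L'$ of class $\pm\gamma v(L)$. So $\Phi_{L'}^{\mp1}\gamma\sigma\in U$. The element $\Phi_{L'}^{\mp1}\gamma\Phi_L^{-1}$ fixes $\pm e$, which proves the claim.

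\emph{Step 2.} Choose $\omega_1$ with $\omega_1^2=1/r^2$ and $|(\beta+i\omega_1)^2|<1$. To do so, take $\omega_1$ parallel to $\beta$ if $\beta^2>0$, and take $\beta\cdot\omega_1$ small otherwise.

Near $\ell/r+i\omega_1$, and off the holes, all points lie in $\Phi_L\Omega$. Those which are not on the slit of $A$ lie in $\Omega_1$. By Step 1, crossing this slit there does not affect goodness.

Let $\omega_0$ be an ample class of square $1/r^2$ for which $A$ is stable. Join it to $\omega_1$ by an arc $\omega_t$ of the same square. No other slit of rank at least $r$ meets the arc $\ell/r+i\omega_t$. Follow a nearby path inside the slit of $A$, avoiding the holes. Both sides of the slit lie in $\Omega$ along this path. So crossing the slit near $\ell/r+i\omega_0$ does not affect goodness either.

The bundle attached to that wall of $U$ is semistable of class $v(A)$, and hence is $A$. So $\Phi_A^{\pm2}U$ is good, and $\Phi_A^2\in G^+$.

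\emph{Step 3.} In the remaining case $r=2$ and $K^2\in\{3,5\}$, and we can assume $\ell=-K$. Suppose $A$ is unstable for $-K$. Its Harder--Narasimhan factors are rigid, and hence are line bundles $L_1\subset A$ and $L_2=A/L_1$. Then $\RHom(L_2,L_1)=\C[-1]$, so $A=\Phi_{L_2}(L_1)$ and $\Phi_A\in G_Y$.

Otherwise $A$ is the unique stable bundle of its class. If $K^2=5$, it is $\Phi_{\OO(-K-f)}\OO(f)$, where $f$ is the class of a conic.

If $K^2=3$, then $Y$ is an anticanonical divisor in a smooth quadric threefold, and $A$ is the restriction of the dual spinor bundle. Indeed this restriction is spherical, is globally generated, and has no map to $\OO_Y$. It is stable because non-zero nef classes on $Z$ have degree at least two. The product of the twists along the restriction of a full exceptional collection is a shift of a line bundle twist \cite{AA}. Applied to $(A(-1),\OO,\OO(1),\OO(2))$, this gives $\Phi_A\in G_Y$.
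\end{proof}

\subsection{Proof of Theorem \ref{two}}
We shall use the hypothesis only for autoequivalences preserving $N_0$.

Let $\Psi$ be graded, and take $\Psi'$ and $\Psi_Y$ as in Proposition \ref{auto}. The lattice $N_0$ is spanned by classes of line bundles, and shadows have class in $N_0$. So $\Psi_Y$ preserves $N_0$. By Proposition \ref{group}, there is a word $\gamma$ such that $\gamma\Psi_Y$ is induced by an automorphism of $Y$. By Proposition \ref{shadow}, $\gamma\Psi'$ then permutes the objects $\iota_*L$ up to shifts.

Put $E=\gamma\Psi'(\OO_x)$. The space $\Hom^*(\iota_*L,E)$ is two-dimensional for every $L$. Taking $L$ very negative shows that $E$ has finite support. Since $E$ is simple with no negative self-extensions, it is a shifted skyscraper sheaf. Comparing degrees for one fixed $L$ shows that the shift is independent of $x$, and we absorb it into $\gamma$. Every skyscraper sheaf occurs, because the objects $E$ span $\D$.

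The functors $\Psi$ and $\Psi'$ differ by an autoequivalence which fixes $U(\B)$ pointwise, and therefore permutes the skyscraper sheaves. So $\gamma\Psi$ permutes them too, and $\Psi$ preserves $\Stab^\dagger(\D)$. Corollary \ref{trans} now gives (a).

For (b), let $\Psi$ be arbitrary. The class $\Psi(p)$ lies in the radical of the Euler form, so it has $r=0$ and $K\cdot c_1=0$. Suppose $c_1\neq0$. Proposition \ref{geo} then gives a stability condition with $\theta=-K\cdot c_1$ and $\cZ(\Psi(p))=0$, contradicting Lemma \ref{langton}. So $\Psi(p)=\pm p$.

Apply Theorem \ref{bkr} to a generic point of $\Psi(\Geo(X))$, obtaining an equivalence $\Psi_1$ from some $X_M$. The functor $\Psi_1^{-1}\Psi$ identifies the skyscraper sheaves up to a shift, so it takes $\Geo(X)$ to $\Geo(X_M)$.

At some point of $\Geo(X)$ the function $\theta$ vanishes on the radical. If $M\neq\emptyset$ there is no such point of $\Geo(X_M)$, since the radical contains a positive combination of a flopped curve and a curve in $Z_M$. So $M=\emptyset$ and $\Psi_1$ is graded. Statement (b) follows from the graded case. \qed

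\section{The case $Z=\PP^1\times\PP^1$}

Now let $Z=\PP^1\times\PP^1$. For a root, $rs=\ell^2+1$ is odd. So no root has rank zero, and any two roots have even pairing. The roots whose holes contain a given point lie in a negative definite lattice. They are therefore of the form $\pm\delta_1,\dots,\pm\delta_k$, with the $\delta_j$ orthogonal and $k\leq2$. For $\PP^2$ there are again no roots of rank zero, and $k\leq1$.

Fix $E\in D^b(Y)$ with $\Hom^{<0}(E,E)=0$, $\End(E)=\C$ and $\ext^1(E,E)\leq2$.

\subsection{Mass near a hole}
Normalize central charges so that their real and imaginary parts are orthonormal. Then $m=m(E)$ is a function on $\Sigma/\widetilde{GL}{}_2^+(\RR)$. Pull back the complete invariant metric of $\mathbb D$, and let $\widehat\Sigma$ be the metric completion.

Let $x\in\widehat\Sigma$ have central charge $\cZ_0$. Decompose orthogonally
\[N_\RR=N_+\oplus N'\oplus\bigoplus\RR\delta_j,\]
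where $N_+$ is the positive plane of $\cZ_0$, and the $\pm\delta_j$ are the roots killed by $\cZ_0$. Nearby central charges are $\cZ_0+\xi$, with $\xi$ vanishing on $N_+$. Up to second order they are normalized and lie at distance $\|\xi\|$.

The point $x$ singles out one component of the covering of
\[\{\xi\text{ small}:\xi(\delta_j)\neq0\text{ for all }j\}.\]
Stable objects have $v^2\geq-2$. So on this component those of class other than $\pm\delta_j$ satisfy $|\cZ|\geq c\|v\|$ for a fixed $c>0$; see \cite[Lemma 8.1]{B3}. We call them \emph{heavy}.

There is a stable object $S_j$ of class $\delta_j$ \cite[Theorem 2.15]{BM2}, unique up to shift. Its mass is too small for it to have a heavy factor, so it is stable throughout the component. The $S_j$ are mutually orthogonal, as one sees by making their phases equal. Their phases $\vartheta=(\vartheta_j)$ can be any real numbers.

Consider a path along which no $|\xi(\delta_j)|$ increases. Only heavy factors can gain mass, so $\log m$ increases at a bounded rate. It follows that $m$ has a limit $m(x)$ along every ray $\xi\to0$. The limit is independent of the ray, because rotations at small radius are short. Also $m(x)\leq e^{C\|\xi\|}m(\sigma)$ throughout the component. Thus $m$ extends to a lower semicontinuous function on $\widehat\Sigma$.

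\subsection{A bound for the slope}

\begin{prop}\label{slope}
There is an absolute constant $C$ with the following property. Suppose that $m(x)>0$, and that $m(x')\geq m(x)-\epsilon\, d(x,x')$ for all $x'\in\widehat\Sigma$. Then
\[2-\ext^1(E,E)+\tfrac12m(x)^2\leq C\epsilon^2.\]
\end{prop}

\begin{proof}
\emph{Step 1: first variation.} Throughout, $\vartheta$ lies in a bounded set and $\xi$ is as small as required. The stable factors $A$ of $E$, counted with multiplicity, then have classes in a finite set. So the phases of the heavy ones cluster at a discrete set $\Delta=\Delta+1$.

For $c\notin\Delta$ put
\[h(c,\vartheta)=\sum_A(-1)^{\lfloor\phi_A-c\rfloor}v(A).\]
This is the class of the sum $H$ of the cohomology objects of $E$ for the heart $\cP(c,c+1]$. As $\xi$ varies it changes only when some $\vartheta_j$ crosses $c+\ZZ$, and then by a multiple of $\delta_j$.

Let $y_j(c)$ be the coefficient of $\delta_j$ in $h(c,\vartheta)$ when $c<\vartheta_j<c+1$. This is a step function of $c$, with jumps in $\Delta$. We drop the index $j$ where possible. Moving the cut $c$ across $\vartheta$ shows that the number of factors which are shifts of $S$ is
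\[\nu(\vartheta)=\tfrac12\big(y(\vartheta)+y(\vartheta-1)\big).\]

Using the limiting phases, define
\[u=\sum_A e^{-i\pi\phi_A}v(A)=u_++u'+\sum u_j\delta_j,\qquad n(\vartheta)=\int_0^1y(\vartheta-a)\sin\pi a\,da.\]
The components $u_+$ and $u'$ are independent of $\vartheta$. Summation by parts gives
\[e^{i\pi\vartheta_j}u_j=\tfrac\pi2n_j(\vartheta_j)-\tfrac i2n_j'(\vartheta_j).\]
The derivative of $m$ along the ray through $\xi$ is $\operatorname{Re}\xi(u)$, and $\cZ_0(u)=m(x)$. Hence
\begin{equation}\label{first}
\|u'\|\leq C\epsilon,\qquad n_j\geq-C\epsilon,\qquad \|u_+\|^2\geq\tfrac12m(x)^2 .
\end{equation}
Call the index $j$ \emph{positive} if $n_j\geq0$ everywhere. If $j$ is not positive, take $\vartheta_j$ to be an approximate minimum of the $C^1$ function $n_j$, chosen so that $|u_j|\leq C\epsilon$.

\emph{Step 2: the function $F(c)=y(c)-y(c-1)$ is non-decreasing.} Taking $\vartheta$ just above $c$ shows that $\nu(c)=\hom(H,S)$. Also $2y(c)=\chi(S,H)$. So
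\[F(c)=\hom(S,H)-\ext^1(S,H)-\ext^2(S,H).\]
The spectral sequence $\Ext^*(S,H)\Rightarrow\Hom^*(S,E)$ has three columns. It gives
\[F(c)=2q(c)-\dim\Hom^*(S,E),\]
where $q(c)$ is the rank of the map $\Hom^*(S,E)\to\Hom(S,H)$.

A map $S[l]\to E$ lies in the kernel precisely when it factors through $\cP(>c+l+1)$. Take all $\vartheta_j=c+\frac12$ and increase $c$. The phases of stable objects rise at rate at most one, so $\cP(>c)$ shrinks. Hence $q$ is non-decreasing.

\emph{Step 3: comparing two filtrations.} Fix a general $a\in(0,1)$, a general $\vartheta$, and a very small $\kappa>0$. Let $\sigma$ have phases $\vartheta$. Let $\sigma'$ have phases $\vartheta_j+a-\kappa$ for positive $j$, and $\vartheta_j$ otherwise.

Rotate from $\sigma$ to $\sigma'$ in unit time. The phases of all stable objects change at rates in a closed subinterval of $(a-1,a)$. Hence a $\sigma$-stable object $A$ has $\sigma'$-phases in $(\phi_A+a-1,\phi_A+a)$.

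Filter the source of $\RHom(E,E)$ by its $\sigma$-semistable factors $A$, and the target by its $\sigma'$-semistable factors $B$. Order the pieces by $\phi'_B-\phi_A$. Give a class in $\Hom^l(A,B)$ the \emph{level} $l+\phi'_B-\phi_A$. By stability and Serre duality, levels lie in $(a-1,a+2)$. Call a class low, middle or high according to which of the three unit subintervals contains its level, and put
\[\mathcal G(a)=\#\text{low}-\#\text{middle}+\#\text{high}=-\sum_{A,B}(-1)^{\lfloor\phi'_B-\phi_A-a\rfloor}\chi(A,B).\]
The differentials of the spectral sequence raise levels by more than one. So a cancelling pair contributes $2$ to $\mathcal G$ if it consists of a low and a high class, and contributes $0$ otherwise.

Now consider the surviving classes. The identity has level less than $a/2$, and so is low. Otherwise the truncation $E_{\geq c}\to E$ at the top heavy phase $c$ would factor through an object generated by the $S_j$. This is impossible, since the truncation map is the identity on the factor of phase $c$.

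By Serre duality, the generator of $\Ext^2(E,E)$ factors through the bottom $\sigma$-factor of $E$. Its level therefore exceeds $a+1$, and it is high. Each class in $\Ext^1(E,E)$ contributes at least $-1$.

For positive $j$, identity maps between shifts of $S_j$ give $\nu(\vartheta_j)\nu(\vartheta_j+a)$ classes of level $a-\kappa$. They cannot be hit by a differential. No level lies in $(a+1-\kappa,a+1]$. So each of them either cancels a high class, or survives as a low class of $\Ext^1(E,E)$. Either way it improves our estimate by $2$. Thus
\begin{equation}\label{count}
\mathcal G(a)\geq2-\ext^1(E,E)+2\sum_{j\text{ positive}}\nu_j(\vartheta_j)\nu_j(\vartheta_j+a).
\end{equation}

\emph{Step 4: integration.} Split $\mathcal G=\mathcal G_0+\sum\mathcal G_j$ according to the summands $N_+\oplus N'$ and $\RR\delta_j$. The term $\mathcal G_0(a)$ is independent of $\vartheta$. Write
\[\langle f\rangle=\frac\pi2\int_0^1f(a)\sin\pi a\,da.\]
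Then $\langle-(-1)^{\lfloor\phi-a\rfloor}\rangle=\cos\pi\phi$. Hence $\langle\mathcal G_0\rangle=\|u'\|^2-\|u_+\|^2$. Likewise $\langle\mathcal G_j\rangle=2|u_j|^2\leq C\epsilon^2$ if $j$ is not positive.

For positive $j$, put $D(\vartheta,a)=\mathcal G_j(a)-2\nu(\vartheta)\nu(\vartheta+a)$. Shift each factor $A$ so that $\vartheta-1<\phi_A\leq\vartheta$. The heavy factors of phase $\phi$ have total $\delta_j$-coefficient equal to $-\frac12$ times the jump of $y$ at $\phi$. Summing over $B$ first, we find
\[D(\vartheta,a)=\int_{\vartheta-1}^{\vartheta}y(\phi+a)\,dy(\phi)+\nu(\vartheta)\big(y(\vartheta+a-1)-y(\vartheta+a)\big).\]
Integration by parts gives
\[D(\vartheta+1-a,a)=-\int_{\vartheta}^{\vartheta+1}y(\phi-a)\,dy(\phi)+\nu(\vartheta+1)\big(y(\vartheta+1-a)-y(\vartheta-a)\big).\]
The integral of the sum of these two expressions against $\sin\pi a$ is
\begin{equation}\label{sum}
-\int_\vartheta^{\vartheta+1}n\,dF+\big(\nu(\vartheta)-\nu(\vartheta+1)\big)\big(n(\vartheta)-n(\vartheta+1)\big).
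\end{equation}
The first term is at most zero, by Step 2 and positivity.

Since $\nu\geq0$, the integer-valued step function $\nu(\vartheta)-\nu(\vartheta+1)$ is neither everywhere positive nor everywhere negative. So it vanishes on an interval or changes sign at a point. As $n$ is continuous, we can choose a general $\vartheta$ for which the second term of \eqref{sum} is at most $\epsilon^2$.

Apply \eqref{count} twice, taking the phases of the positive indices to be first $\vartheta_j$ and then $\vartheta_j+1-a$. Averaging and integrating gives
\[\|u'\|^2-\|u_+\|^2\geq2-\ext^1(E,E)-C\epsilon^2 .\]
The result follows from \eqref{first}.
\end{proof}

\subsection{Proof of Theorem \ref{one}}
By Ekeland's variational principle \cite{Ek}, for every $\epsilon>0$ there is an $x\in\widehat\Sigma$ with $m(x')\geq m(x)-\epsilon\,d(x,x')$ for all $x'$. Proposition \ref{slope} therefore shows that $\inf m=0$. If $E$ is spherical, it shows that $m$ vanishes at some point of $\widehat\Sigma$.

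Let $\Psi$ be an autoequivalence of $D^b(Y)$ preserving $N_0$. By Lemma \ref{orbits} we can assume that $\Psi(e)=e$. Take $E=\Psi(\OO_y)$, and choose $\sigma\in\Sigma$ at which its mass $m$ is very small. Each stable factor $A$ of $E$ satisfies
\[|(v(A),e)|\leq m^2+m\sqrt{m^2+2}<1.\]
So $A$ has rank zero, and is not spherical. But $E$ has at most one non-spherical stable factor, counted with multiplicity \cite[Proposition 2.9]{HMS}. Thus $E$ is stable. By Proposition \ref{group}, after composing $\Psi$ with an element of $G^+$ we can assume that $E$ is a skyscraper sheaf.

Then $\Psi$ takes an open set of skyscraper sheaves to skyscraper sheaves. Every $\Psi(\OO_{y'})$ is orthogonal to a general point, and so has torsion cohomology sheaves $H^i$. The usual spectral sequence gives $\sum\ext^1(H^i,H^i)\leq2$. A non-zero torsion sheaf on $Y$ has $v^2\geq0$, and hence $\ext^1\geq2$. So $\Psi(\OO_{y'})$ is a shift of a single sheaf, of class $e$. Therefore $\Psi\in G^+$, and $\Psi$ preserves $\Sigma$. Statements (a) and (b) now follow from the proof of Theorem \ref{two}.

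Finally let $S\in\D$ be spherical. By Lemma \ref{orbits} and Proposition \ref{shadow}, we can assume that $E=\sh(S)$ has class $\delta=v(\OO_Y)$. Near a zero of $m$, all stable factors of $E$ are shifts of the orthogonal objects $S_j$. Since $E$ is simple with no negative self-extensions, it is a shift of one of them.

So $E$ is stable at a point close to a general point of the hole of $\delta$. Its mass being small, it remains stable along any path which stays close enough to that hole and away from the others. The same applies to $\OO_Y$. The complement of the other holes in the hole of $\delta$ is connected. Hence $E$ and $\OO_Y$ are stable at two points of $\Sigma$ lying over the same point of $\mathbb D$.

A deck transformation therefore takes $E$ to a shift of $\OO_Y$. It lies in $G^+$ by Proposition \ref{group}. Automorphisms of $Y$ fix $\OO_Y$, so $\gamma E=\OO_Y$ for some word $\gamma$. By Proposition \ref{shadow}, $\gamma S$ is a shift of $\iota_*L$ for a line bundle $L$. This proves (c). \qed

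\end{document}
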